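\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\renewcommand\leq{\leqslant}\renewcommand\geq{\geqslant}
\newcommand\Z{\mathbb Z}\newcommand\Q{\mathbb Q}\newcommand\F{\mathbb F}
\newcommand\PP{\mathbb P}\newcommand\Aff{\mathbb A}\newcommand\Gm{\mathbb G_m}
\newcommand\cA{\mathcal A}\newcommand\cD{\mathcal D}\newcommand\cL{\mathcal L}
\newcommand\cO{\mathcal O}\newcommand\cX{\mathcal X}\newcommand\gS{\mathfrak S}
\newcommand\kb{{\bar k}}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\inv}{inv}\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}

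\title[Ranks of specializations of abelian varieties]{Abelian varieties with rational $2$-torsion and the ranks of their specializations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G10, 11G30, 14G05.}
\keywords{Mordell-Weil rank, specialization, Cassels-Tate pairing, hyperelliptic Jacobians.}

\begin{document}
\begin{abstract}
We prove that over every number field $k$, and for all integers $r\geq 0$ and $g\geq\max(2,r^6)$, there are infinitely many absolutely simple Jacobians of dimension $g$ and rank exactly $r$. They are specializations of abelian varieties over $k(t)$ of a kind that we call \emph{admissible}. For any admissible variety we find a dense set of specializations whose $2^\infty$-Selmer corank is at most the number of independent Tate classes of the family. When these classes are algebraic, the rank does not jump at these specializations.
\end{abstract}

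\maketitle

\section{Introduction}
Let $k$ be a number field, and let $A$ be an abelian variety over $k(t)$ without constant part. By Silverman's specialization theorem \cite{Si}, the inequality
\begin{equation}\label{eq: silverman}
\rank A_t(k)\geq \rank A(k(t))
\end{equation}
holds for all but finitely many $t\in k$. One says that the rank \emph{jumps} at $t$ if it is strict. This note is concerned with finding values of $t$ at which the rank does not jump, and with using them to construct abelian varieties of prescribed rank.

Most of what is known concerns elliptic curves. Caro and Pasten \cite{CP} conjectured that a non-isotrivial elliptic curve over $\Q(t)$ has infinitely many specializations without rank jump, and Zywina \cite{Z1} gave an unconditional example. Mazur and Rubin \cite{MR} proved that every number field carries elliptic curves of rank $0$. The same was proved for rank $1$ by Koymans and Pagano \cite{KP} and by Zywina \cite{Z2}, who combined $2$-descent with Kai's theorem on prime values of linear forms. The following statement is Theorem 1.1 of \cite{Z3}.

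\begin{theorem}[Zywina]
Let $k$ be a number field and let $0\leq r\leq 4$. There are infinitely many elliptic curves over $k$ of rank $r$, pairwise non-isomorphic over $\kb$.
\end{theorem}

Savoie \cite{Sa} reached rank $6$ over $\Q(i)$, and Achenjang and Woo \cite{AW} obtained rank $2$ in families of quadratic twists over $\Q$. In higher dimension the natural question is which ranks are attained, over a given field and in a given dimension, by infinitely many absolutely simple varieties. Koymans and Morgan \cite{KM} treated rank $1$. In Section \ref{section: arrangements} we show that every rank is attained, over every number field, as soon as the dimension is large.

\begin{theorem}\label{theorem: ranks}
Let $k$ be a number field, and let $r\geq 0$ and $g\geq\max(2,r^6)$ be integers. There are infinitely many hyperelliptic curves of genus $g$ over $k$, pairwise non-isomorphic over $\kb$, whose Jacobians $J$ satisfy $\End_\kb(J)=\Z$ and $\rank J(k)=r$. The $2$-primary parts of their Tate-Shafarevich groups are finite.
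\end{theorem}

We do not expect the bound on $g$ to be optimal. Over cyclotomic fields we also give examples with $r=g$ (Proposition \ref{prop: cyclotomic}).

We deduce Theorem \ref{theorem: ranks} from a general converse to \eqref{eq: silverman}. It applies to the \emph{admissible} varieties of Definition \ref{def: admissible}: their $2$-torsion and their points of bad reduction are rational, and their bad fibres satisfy two further conditions. Let $V$ be the rational $2$-adic Tate module of $A$, regarded as a local system on a dense open set $j\colon U\hookrightarrow\PP^1_k$, and put
\[
h(A)=\dim H^1(\PP^1_\kb,j_*V)^{G_k}.
\]
One has $\rank A(k(t))\leq h(A)$, and Tate's conjecture predicts equality. Section \ref{section: admissible} contains the proof of the following result.

\begin{theorem}\label{theorem: main}
Let $A/k(t)$ be admissible. The set of $t\in k$ with
\[
\corank\Sel_{2^\infty}(A_t/k)\leq h(A)
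\]
is dense in $\prod_{v\nmid\infty}\PP^1(k_v)$. In particular, if $h(A)=\rank A(k(t))$, then for a dense set of $t$ the rank does not jump and the $2$-primary part of the Tate-Shafarevich group of $A_t$ is finite.
\end{theorem}

The specialization theorem of \cite{Z3} concerns elliptic surfaces of geometric genus $0$, under hypotheses which ensure that a first descent computes the rank. We make no such hypothesis. The family may carry torsors of any $2$-power order that contribute to the Selmer groups of all the fibres under consideration. We show that the Cassels-Tate pairing between these torsors does not vary with $t$, and then choose $t$ so that the rest of the $2$-Selmer group is just large enough to pair with the radical. The control of a Selmer group in a pencil by auxiliary primes goes back to Swinnerton-Dyer and to Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer \cite{CSS}. A second descent was added to their method, for quadratic twists, by Harpaz \cite{Hp}. Constancy of the Cassels-Tate pairing in a pencil is discussed by Colliot-Th\'el\`ene and Poonen \cite{CTP}.

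\section{Admissible varieties}\label{section: admissible}
Let $A/k(t)$ be a principally polarized abelian variety of dimension $g\geq1$. Let $\cA\to\PP^1_k$ be the identity component of its N\'eron model, and put $M=A[2]$. We write $m\cdot m'\in\F_2$ for the Weil pairing on $M$. A point $e\in\PP^1(k)$ is \emph{nodal} if $\cA_e$ is semiabelian of toric rank one. If $M$ is rational, the \emph{vanishing point} of $e$ is the element of $M$ that specializes to the point of order $2$ of the torus.

\begin{definition}\label{def: admissible}
The variety $A$ is \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item[(a)] The points of $M$ are defined over $k(t)$, and the points of bad reduction are defined over $k$.
\item[(b)] The geometric component groups of the N\'eron model have no element of order $4$.
\item[(c)] There is a set $I$ of nodal points whose vanishing points generate $M$, and any two elements of $I$ are joined by a walk of even length. Here two elements of $I$ are adjacent if their vanishing points have nontrivial Weil pairing.
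\end{enumerate}
\end{definition}

In this section $A$ is admissible. The proof of Theorem \ref{theorem: main} is given at the end, after some preparation.

Choose the coordinate $t$ so that the bad points $e_1,\dots,e_{d-1}$ are nonzero elements of $\cO_k$. Put $e_d=\infty$ and $U=\PP^1_k\setminus\{e_1,\dots,e_d\}$. We use the linear forms and local parameters
\[
\pi_i=x-e_iy,\quad \tau_i=t-e_i\quad (i<d),\qquad \pi_d=y,\quad\tau_d=1/(t-e_1),
\]
where $t=x/y$. We regard $I$ as a set of indices, with vanishing points $m_i$. Fix $(x_0,y_0)\in\cO_k^2$ at which all the $\pi_i$ are nonzero and totally positive, and put $t_0=x_0/y_0$. Such values $t_0$ are dense in $\prod_{v\nmid\infty}\PP^1(k_v)$. It is therefore enough to find suitable $t$ close to $t_0$ at a given finite set of finite places.

\subsection*{Selmer classes over the line}
Let $M_i\subseteq M$ be the subgroup of points that specialize into $\cA_{e_i}$. For $i\in I$ we have $M_i=m_i^\perp$, by Grothendieck's orthogonality theorem. Hence $\bigcap_iM_i=0$.

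We identify $H^1(U,M)$ with $k[U]^*\otimes M$, and similarly over fields. The natural map
\[
\iota\colon k[U]^*\otimes M\longrightarrow H^1(U,A[2^\infty])
\]
has kernel $A(k(t))[2^\infty]/2$, of dimension $2g$. A class of $H^1(U,A[2^\infty])$ is \emph{regular at $e_i$} if it extends to $H^1(U\cup\{e_i\},\cA[2^\infty])$. By excision, this means that its restriction to $k((\tau_i))$ comes from
\[
H^1(k[[\tau_i]],\cA[2^\infty])=H^1(k,\cA_{e_i}[2^\infty]).
\]
Let $\gS$ be the group of classes $b$ that are regular at every $e_i$ and satisfy $b(t_0)\in\Sel_{2^\infty}(A_{t_0}/k)$. They all extend to $\PP^1_k$.

\begin{lemma}\label{lemma: generic selmer}
The group $\gS$ is cofinitely generated, of corank at most $h(A)$. Each $b\in\gS$ can be written as $2z$ with $z\in H^1(U,A[2^\infty])$, and for each $i$ there is then an element $\gamma_i\in k[U]^*\otimes M$ such that $z-\iota(\gamma_i)$ is regular at $e_i$.
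\end{lemma}
\begin{proof}
Since $\bigcap M_i=0$, the sheaf $\cA[2^\infty]$ has no nonzero section over $\PP^1_\kb$. Therefore $H^1(\PP^1_k,\cA[2^\infty])=H^1(\PP^1_\kb,\cA[2^\infty])^{G_k}$. This group is cofinitely generated of corank $h(A)$, because the rational Tate module of $\cA$ is $j_*V$.

Extend $b$ to $\PP^1_k$. The obstruction to halving it lies in $H^2(\PP^1_k,\cA[2])$, which maps to
\[
H^2(\PP^1_k,M)=(\Br(k)[2]\oplus\Pic(\PP^1_k)/2)\otimes M.
\]
Thus it restricts, over $U$ and over each $k[[\tau_i]]$, to one and the same element of $\Br(k)[2]\otimes M$. This element is zero, because $b(t_0)$ is everywhere locally divisible by $2$. So $z$ exists. As $H^2(k,M_i)$ injects into $H^2(k,M)$, the class $b$ also has a half $z_i$ in $H^1(k[[\tau_i]],\cA[2^\infty])$. The difference $z-z_i$ comes from $k((\tau_i))^*\otimes M$, onto which $k[U]^*\otimes M$ surjects.
\end{proof}

Write $\gS$ as the direct sum of a divisible group and a finite group $F$, and put $f=\dim F/2F$. Let $R\subseteq F$ be the radical of the form $(b,b')\mapsto\langle b(t_0),b'(t_0)\rangle$ given by the Cassels-Tate pairing. Choose $b_1,\dots,b_\rho\in R$ whose classes form a basis of the image of $R$ in $F/2F$. For each $b_s$ fix $z_s$ and $\gamma_{s,i}$ as in Lemma \ref{lemma: generic selmer}.

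\subsection*{The Cassels-Tate pairing}
We use Manin's description of the pairing (see \cite[Remark I.6.11]{Mi} and \cite{PS}). Let $X$ be an everywhere locally soluble torsor with class $b$. If $\beta\in\ker(\Br X\to\Br X_\kb)$ and $b'$ have the same image in $H^1(k,\Pic X_\kb)$, then
\[
\langle b,b'\rangle=\pm\sum_v\inv_v\beta(P_v)
\]
for any local points $P_v$, with a universal sign. We also need the equalities $H^3(k,\kb^*)=0$ and $H^3(k,\Z)=H^2(k,\Q/\Z)=0$, due to Tate (see \cite[I.4]{Mi}). Their use for lifting Brauer classes in a pencil is taken from Harari \cite{Hr}.

\begin{proposition}\label{prop: pairing}
Let $S$ be a sufficiently large finite set of places. Let $x,y\in\cO_S$ be coprime, with all $\pi_i(x,y)$ totally positive, and with $(x,y)$ close enough to $(x_0,y_0)$ at the finite places of $S$. Then, for all $b,b'\in F$, the class $b(t)$ lies in $\Sel_{2^\infty}(A_t/k)$ and
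\[
\langle b(t),b'(t)\rangle=\langle b(t_0),b'(t_0)\rangle.
\]
\end{proposition}
\begin{proof}
Let $\cX\to\PP^1_k$ be an $\cA$-torsor extending $b$. It is smooth with geometrically integral fibres, and proper over $U$. We have $H^q(U_\kb,\Gm)=0$ for $q>0$ and $\kb[U]^*=\kb^*\times\Z^{d-1}$, so $H^3(U,\Gm)=0$. By the Leray spectral sequence, the image of $b'$ in $H^1(U,\Pic_{\cX_U/U})$ comes from a class $\beta\in\Br\cX_U$ that vanishes on geometric fibres.

The class $b'$ is trivial over the fraction field of the strict henselization at $e_i$. This field has trivial Brauer group, so $\beta$ becomes zero over it. Hence the residue of $\beta$ along $\cX_{e_i}$ dies over $\kb$, and is a character $\chi_i$ of $G_k$. After subtracting $\sum_{i<d}(\chi_i,\tau_i)$ we may assume, by purity, that $\beta$ extends over $\Aff^1$. Then $\beta-(\omega,\tau_d)$ extends over $\PP^1\setminus\{e_1\}$ for some character $\omega$. Take $S$ so large that all these objects are defined over $\cO_S$ and $y_0$ is an $S$-unit.

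For $v\notin S$, Lang's theorem gives an integral point $P_v$ of $\cX$ above $t$. Whether or not $y$ is a unit at $v$, we get $\inv_v\beta(P_v)=\inv_v(\omega,y)$. By reciprocity these places contribute $-\sum_{v\in S}\inv_v(\omega,y)$, which has the same value for $y$ as for $y_0$. For $v\in S$ the fibre above $t_0$ has a local point. It can be moved to the fibre above $t$ without changing the value of $\beta$. At a real place we use here that $t$ and $t_0$ lie in the same component of $U(k_v)$.
\end{proof}

\subsection*{Local conditions}
For $t\in U(k_v)$ let $L(t)\subseteq k_v^*\otimes M$ be the Kummer image, that is, the kernel of the map to $H^1(k_v,A_t)$. It is its own annihilator under local duality. It has dimension $2g$ if $v$ is finite and odd. Let $\delta\colon M\to k[U]^*\otimes M$ be the Kummer map on the $2$-torsion sections.

We shall use the quadratic forms of Poonen and Rains \cite[\S4]{PR}. Consider the theta group of the symmetric line bundle obtained by restricting the Poincar\'e bundle to the diagonal. Its connecting map gives a quadratic form $q_v$ on $k_v^*\otimes M$, whose bilinear form is the local duality pairing and which vanishes on $L(t)$. For $t\in U(k)$, the sum of the $q_v$ vanishes on $k^*\otimes M$. The elements of order dividing $4$ in the theta group form a finite \'etale group scheme $\mathcal G$ over $U$, which is an extension of $M$ by $\mu_4$. An automorphism that is trivial on $M$ and on $\mu_4$ lies in $\operatorname{Hom}(M,\mu_2)$. So $\mathcal G$ is split by the square roots of finitely many elements of $k[U]^*$.

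We now fix a finite set of places $S$ as in Proposition \ref{prop: pairing}, large enough to have the following properties.
\begin{itemize}
\item It contains the archimedean places, the places above $2$, those of norm at most $2d$, and those at which we wish to approximate $t_0$. The ring $\cO_S$ is principal.
\item The $\pi_i(x_0,y_0)$, the finite $e_i$ and their differences are $S$-units. The torus at each $i\in I$ is split by the square root of an $S$-unit.
\item The functions that occur in $\delta(M)$, in the $\gamma_{s,i}$ and in the splitting of $\mathcal G$ are products of an $S$-unit and powers of the $\tau_i$.
\item The group $\cA$ extends to a smooth group scheme with connected fibres over $\PP^1_{\cO_S}$, abelian away from the $e_i$. The subgroups $M_i$, and the semiabelian structure at $e_i$ for $i\in I$, extend as well.
\item The classes $z_s$ extend over the complement of the $e_i$ in $\PP^1_{\cO_S}$, and $z_s-\iota(\gamma_{s,i})$ also extends across $e_i$.
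\end{itemize}
Let $v\notin S$ and $t\in U(k_v)$. If $t$ is congruent to no $e_i$, then $L(t)=\cO_v^*\otimes M$ and $z_s(t)$ is trivial in $H^1(k_v,A_t)$. If $t\equiv e_i$, Lang's theorem shows that $z_s(t)$ and $\gamma_{s,i}(t)$ have the same image in $H^1(k_v,A_t)$, and that $\cO_v^*\otimes M_i\subseteq L(t)$.

\begin{lemma}\label{lemma: local}
Let $v\notin S$, and let $t\in U(k_v)$ be congruent to $e_i$.
\begin{enumerate}
\item If $\ord_v\tau_i(t)=1$, then $L(t)=\delta(M)(t)+\cO_v^*\otimes M_i$, and its unramified part is $\cO_v^*\otimes M_i$.
\item If $i\in I$ and all $S$-units are squares in $k_v$, then $L(t)=k_v^*\otimes m_i+\cO_v^*\otimes m_i^\perp$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write the local monodromy at $e_i$ on $T_2A$ as $1+2\partial$. Then $M_i=(\ker\partial)/2$, and the $2$-part of the component group is the torsion of the cokernel of $2\partial$. By condition (b), the reduction of $\partial$ modulo $2$ has rank $2g-\dim M_i$. In case (1) the valuation of $\delta(m)(t)$ is $\partial m$. So the stated subgroup of $L(t)$ has dimension at least $2g$, and both assertions follow.

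In case (2) the torus is split. Rigid uniformization gives a homomorphism $\Gm\to A_t$ that sends $-1$ to $m_i$, and so $k_v^*\otimes m_i\subseteq L(t)$ by Hilbert's Theorem 90. We conclude again by counting dimensions.
\end{proof}

\subsection*{Prime values of linear forms}
The analytic input is \cite[Theorem 1.1]{Ka}, in its refined form with sign conditions.

\begin{theorem}[Kai]\label{theorem: kai}
Let $\psi_1,\dots,\psi_n\in\cO_k[X,Y]$ have degree one and pairwise non-proportional linear parts. Suppose that no prime ideal divides all the values of $\prod\psi_i$, and that at each real place the linear parts are simultaneously positive at some point. Then the number of points of $\cO_k^2$ of size at most $H$ at which every $\psi_i$ is a totally positive generator of a prime ideal is $\gg H^{2[k:\Q]}/(\log H)^n$.
\end{theorem}

A \emph{datum} $\cD$ consists of a finite set of places $\Sigma\supseteq S$ and of points $p_v\in k_v^2$, for $v\in\Sigma$, at which no $\pi_i$ vanishes. We require that $p_v=(x_0,y_0)$ for $v\in S$, that $p_v$ is a primitive vector of $\cO_v^2$ for $v\notin S$, and that each ideal $\prod_{v\in\Sigma\setminus S}v^{\ord_v\pi_i(p_v)}$ is principal. A point $p=(x,y)\in\cO_k^2$ is \emph{adapted} to $\cD$ if
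\begin{itemize}
\item $p$ is sufficiently close to $p_v$ at the finite places of $\Sigma$;
\item the $\pi_i(p)$ are totally positive and generate distinct primes $v_1,\dots,v_d$ of $\cO_\Sigma$;
\item $x$ is a square modulo $v_d$.
\end{itemize}
Here ``sufficiently close'' means that Proposition \ref{prop: pairing} applies, and that the finitely many locally constant functions of $p$ considered below take their values at $p_v$.

\begin{lemma}\label{lemma: adapted}
For every datum, the adapted points give infinitely many values of $t$.
\end{lemma}
\begin{proof}
Let $\vartheta_i$ generate the ideal $\prod v^{\ord_v\pi_i(p_v)}$, the product being over the finite places of $\Sigma$. Let $n_0\in\cO_k$ be highly divisible by the primes of $\Sigma$ and prime to all others. Choose a totally positive prime element $c\equiv1\pmod{n_0}$. Restrict $(x,y)$ to a class modulo $n_0c$ that approximates the $p_v$, in which the $\pi_i$ are units modulo $c$ and $y$ is a non-residue modulo $c$.

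Theorem \ref{theorem: kai} applies on this class to the $2d-1$ functions $\pi_i(x,y)/\vartheta_i$ and $\pi_i(cx,y)/\vartheta_i$. If two of the primes attached to $(x,y)$, or two of those attached to $(cx,y)$, coincide, then all the primes attached to that point do. In that case $t-e_1$ and $t-e_2$ are $\Sigma$-units, which leaves finitely many values of $t$. Each value accounts for only $O(H^{[k:\Q]})$ points, so we may discard these, and infinitely many values remain.

Finally, the product formula for the Hilbert symbol $(c,y)$ shows that $c$ is a non-residue modulo $v_d$. So one of $(x,y)$ and $(cx,y)$ is adapted.
\end{proof}

\subsection*{Auxiliary places}
Treating the $z_s$ and the $\pi_i$ as symbols, we form the finite-dimensional $\F_2$-vector spaces
\begin{align*}
W=W(\Sigma)&=\bigoplus_s\F_2z_s\ \oplus\ \Big(\cO_\Sigma^*\times\prod_{i\leq d}\pi_i^\Z\Big)\otimes M,\\
W_0&=\bigoplus_s\F_2z_s\ \oplus\ \Big(\cO_S^*\times\prod_{i<d}(\pi_i/\pi_d)^\Z\Big)\otimes M\ \subseteq\ W.
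\end{align*}
We write their elements as $w=\sum c_sz_s+\alpha$ with $c_s\in\{0,1\}$. Evaluation at an adapted point gives maps $\res_v\colon W\to H^1(k_v,A_t)$. They are additive, since $2z_s(t)=b_s(t)$ is a Selmer class. Let $N$ be the intersection of their kernels, and let $N'\subseteq N$ be the subspace on which all the $c_s$ vanish. The map $\res_v$ is zero for $v\notin\Sigma\cup\{v_1,\dots,v_d\}$, and $\cO_\Sigma$ is principal. Hence evaluation gives
\begin{equation}\label{eq: selmer}
N'\simeq\Sel_2(A_t/k).
\end{equation}

\begin{lemma}\label{lemma: independence}
The spaces $N$ and $N'$ depend only on $\cD$. Suppose that $\cD$ is enlarged by places $v$ at which all $\ord_v\pi_i(p_v)$ are even. Then the conditions imposed on an element of $W(\Sigma)$ at $\Sigma$ and at $v_1,\dots,v_d$ do not change.
\end{lemma}
\begin{proof}
Local solubility is locally constant in a smooth proper family. So the kernel of $\res_v$ is determined by $p_v$ when $v\in\Sigma$.

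By Lemma \ref{lemma: local}(1), the kernel of $\res_{v_i}$ is determined by the quadratic characters at $v_i$ of the $\Sigma$-units and of the $\pi_j$ with $j\neq i$. The character of a $\Sigma$-unit $a$ is $\prod_{v\in\Sigma}(a,\pi_i)_v$. At $v_d$ we have $\pi_j\equiv x$, which is a square. At $v_i$ with $i<d$ we have $\pi_j\equiv(e_i-e_j)y$ for $j<d$. The character of $y$ there is $\prod_{v\in\Sigma}(y,\pi_i)_v$, because the symbol at $v_d$ is trivial. These products depend only on $\cD$, and the places added in the statement contribute trivial factors to them.
\end{proof}

\begin{lemma}\label{lemma: first datum}
There is a datum such that, for it and for all its enlargements,
\[
N\cap W_0\subseteq N'\qquad\text{and}\qquad\dim(N\cap W_0)\leq\dim\gS[2]+2g.
\]
\end{lemma}
\begin{proof}
Let $w=\sum c_sz_s+\alpha\in W_0$, and regard $\alpha$ as an element of $k[U]^*\otimes M$. Suppose that for some $i$ the element $\gamma=\sum c_s\gamma_{s,i}+\alpha$ does not lie in the subgroup $\delta(M)+k^*\otimes M_i$ of $k((\tau_i))^*\otimes M$. We claim that there are infinitely many $v$ such that $\gamma(t)\notin L(t)$ whenever $\ord_v\tau_i(t)=1$. By Lemma \ref{lemma: local}(1), this is clear if the valuation of $\gamma$ is not that of an element of $\delta(M)$. Otherwise $\gamma$ is congruent modulo $\delta(M)$ to an element of $\cO_S^*\otimes M$ with nonzero image in $\cO_S^*\otimes M/M_i$, and the claim follows from Chebotarev's theorem.

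Let $h_k$ be the class number of $k$. For each such $w$, add to $S$ a set of $h_k$ new places of this kind, all in one ideal class, with $\ord_v\pi_i(p_v)=1$. This defines a datum.

For any enlargement of it, an element $w\in N\cap W_0$ defines a class $\sum c_sz_s+\iota(\alpha)$ that is regular at every $e_i$. Its value at $t_0$ is a Selmer class, since $p_v=(x_0,y_0)$ for $v\in S$ and $t_0$ is congruent to no $e_i$ outside $S$. So this class lies in $\gS$. Doubling it gives $\sum c_sb_s\in2\gS$, and therefore all the $c_s$ vanish. Thus $\alpha\in\iota^{-1}(\gS[2])$, which proves the bound.
\end{proof}

We have $W/W_0=\Theta\otimes M$, where $\Theta$ is the quotient of $(\cO_\Sigma^*/\cO_S^*)\times y^\Z$ by squares. For $w\in W$ and $i\in I$, let $w^{(i)}\in\Theta$ be the contraction of the class of $w$ with $m_i$. Since the $m_i$ generate $M$, all the $w^{(i)}$ vanish only when $w\in W_0$.

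Let $\xi\colon\Theta\to\F_2$ be linear and let $i\in I$. A \emph{test place} for $(i,\xi)$ is a place $v\notin\Sigma$ at which the quadratic character of the $\Sigma$-units is given by $\xi$. Such places exist by Chebotarev's theorem. We add $v$ to the datum with the point
\[
p_v=\big(y_v(e_i+\varpi_v^{2h_k}),\,y_v\big),
\]
where $\varpi_v$ is a uniformizer and $y_v$ is a unit of character $\xi(y)$. All the $S$-units and all the $\tau_j(t)$ are then squares in $k_v$. By Lemma \ref{lemma: local}(2), an element $w\in W(\Sigma)$ satisfies $\res_v(w)=0$ if and only if $\xi(w^{(i)})=0$.

\begin{lemma}\label{lemma: one place}
Add a test place for $(i,\xi)$, and let $\varphi(w)=\xi(w^{(i)})$. If $\varphi$ is nonzero on $N$, then $\dim N$ does not increase. The dimension of $N'$ decreases by one if $\varphi$ is nonzero on $N'$, and increases by one otherwise.
\end{lemma}
\begin{proof}
Let $v$ be the new place. By Lemma \ref{lemma: independence}, the new space $N$ meets $W(\Sigma)$ in the kernel of $\varphi$ on the old one. This intersection has codimension at most one in the new space, because the valuations of elements of $L(t)$ lie in $\F_2m_i$. This proves the first assertion.

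For the second we argue as in \cite{KMR}. Take a point adapted to the new datum, and put $L_0=\cO_v^*\otimes M$ and $L_1=L(t)$. The old and the new $N'$ are the groups of classes that satisfy the Selmer conditions of $A_t$ away from $v$ and lie in $L_0$, respectively $L_1$, at $v$. By Poitou-Tate duality, the analogous group for $L_0+L_1$ maps onto a line of the plane $(L_0+L_1)/(L_0\cap L_1)$. By reciprocity, $q_v$ vanishes on this group.

The form $q_v$ vanishes on $L_1$. It also vanishes on $L_0$: the group $\mathcal G_t$ is constant over $k_v$, so unramified classes lift to it. Hence $q_v$ descends to the plane and is nonzero on its third line. Our line is therefore the image of $L_0$ or of $L_1$. It is the image of $L_0$ exactly when $\varphi$ is nonzero on the old $N'$.
\end{proof}

A single test place detects only linear forms of a special shape. We say that a linear form on $N$ is \emph{visible at $i$} if it equals $w\mapsto\xi(w^{(i)})$ for some $\xi$. The next lemma removes this restriction.

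\begin{lemma}\label{lemma: visible}
Let $i_0\in I$. Any datum can be enlarged so that the triple $(N,N',N\cap W_0)$ is replaced by an isomorphic one, and every linear form on $N/(N\cap W_0)$ becomes visible at $i_0$.
\end{lemma}
\begin{proof}
Let $\varphi(w)=\xi(w^{(i)})$, and let $j\in I$ be adjacent to $i$. Add a test place $v$ for $(i,\xi)$, and let $\varpi$ generate the corresponding prime of $\cO_\Sigma$. Choose a prime element $a\in\cO_k$, generating a new place $u$, which is a square at all places of $\Sigma$ and a non-residue at $v$. By reciprocity the $\Sigma$-units are squares at $u$, while $\varpi$ is not. Add $u$ as a test place for $j$, with $y_u=1$.

An element of the new $W$ has the form $w+\varpi\otimes n+a\otimes n'$, with $w\in W(\Sigma)$ and $n,n'\in M$. The condition at $u$ says that $n'\in\F_2m_j$ and $n\cdot m_j=0$. The condition at $v$ forces $n\in\F_2m_i$, hence $n=0$, and it then says that $n'\cdot m_i=\varphi(w)$. The element $a$ is a square at $\Sigma$. It is also a square at each $v_l$, by the product formula for $(a,\pi_l)$. By Lemma \ref{lemma: independence}, the new $N$ is thus the image of the old one under
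\[
w\longmapsto w+\varphi(w)\,a\otimes m_j.
\]
This isomorphism respects $N'$ and $N\cap W_0$.

A form that was visible at some index remains so, as one sees by extending its character trivially on $a$ and $\varpi$. Moreover $\varphi$ is now visible at every $l$ adjacent to $j$, by means of the valuation at $u$. Repeating this along a walk of even length, we make $\varphi$ visible at $i_0$. The forms that were visible at the various $i\in I$ span the dual of $N/(N\cap W_0)$, so finitely many steps suffice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: main}]
Start with the datum of Lemma \ref{lemma: first datum}. As long as $N'\not\subseteq W_0$, there is a test place that lowers $\dim N'$, by Lemma \ref{lemma: one place}. So we reach a datum with $\dim N'\leq\dim\gS[2]+2g$.

Suppose now that $N\neq N'$. Since $N\cap W_0\subseteq N'$, Lemma \ref{lemma: visible} allows us to make a nonzero linear form on $N/N'$ visible. The corresponding test place raises $\dim N'$ by one and does not raise $\dim N$. As $\dim N/N'\leq\rho$, after at most $\rho$ such steps we have
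\begin{equation}\label{eq: final datum}
N=N',\qquad\dim N'\leq\dim\gS[2]+2g+\rho.
\end{equation}
Take a point adapted to this datum, and put $D=\Sel_{2^\infty}(A_t/k)$. By \eqref{eq: selmer} and \eqref{eq: final datum},
\begin{equation}\label{eq: upper}
\dim D[2]=\dim N'-2g\leq\corank\gS+f+\rho.
\end{equation}

The classes $b_s(t)$ are linearly independent in $D/2D$. Indeed, suppose that $\sum c_sb_s(t)=2b$ with $b\in D$. Then $b-\sum c_sz_s(t)$ comes from an element $\alpha\in k^*\otimes M$, which is unramified outside $\Sigma\cup\{v_1,\dots,v_d\}$. This gives an element $\sum c_sz_s+\alpha$ of $N$, and all the $c_s$ vanish because $N=N'$.

Let $E$ be the quotient of $D$ by its maximal divisible subgroup. It is finite, $E/2E=D/2D$, and the Cassels-Tate pairing on $E$ is perfect. Let $\bar F$ be the image of $F$ in $E$. By Proposition \ref{prop: pairing}, the kernel of $F\to\bar F$ lies in $R$, and $R$ maps into $\bar F^\perp$. The independence of the $b_s(t)$ now has two consequences. The kernel lies in $2F$, so that $\dim\bar F/2\bar F=f$. Also, the image of $\bar F^\perp$ in $E/2E$ has dimension at least $\rho$. Since $E/\bar F^\perp$ is dual to $\bar F$, we obtain
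\[
\dim E/2E\geq f+\rho.
\]
Together with \eqref{eq: upper} and Lemma \ref{lemma: generic selmer}, this gives
\[
\corank D=\dim D[2]-\dim E/2E\leq\corank\gS\leq h(A).
\]
By Lemma \ref{lemma: adapted} there are infinitely many such $t$, as close as we wish to $t_0$ at the finite places of $S$. Finally, $A$ has no constant part because $\bigcap M_i=0$. So the last assertion of the theorem follows from \eqref{eq: silverman}.
\end{proof}

\section{Line arrangements and Jacobians of prescribed rank}\label{section: arrangements}
In this section we construct admissible varieties for which both the rank and $h(A)$ can be computed.

Let $g\geq2$, and let $\ell_1,\dots,\ell_{2g+2}$ be linear forms over $k$ that define distinct lines in $\PP^2$. Let $O\in\PP^2(k)$ lie on none of them, and on no line joining two singular points of their union. The lines through $O$ cut out a pencil of hyperelliptic curves of genus $g$ on the double plane $w^2=\prod\ell_i$. Let $A/k(t)$ be the Jacobian of its generic member. The \emph{graph} of the arrangement has the lines as vertices, and an edge for each point that lies on exactly two of them.

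\begin{proposition}\label{prop: arrangement}
Suppose that the graph is connected and has a vertex of degree at least $3$. Then $A$ is admissible. If moreover $h(A)=\rank A(k(t))=r$, then the pencil contains infinitely many curves over $k$, pairwise non-isomorphic over $\kb$, whose Jacobians have rank $r$, geometric endomorphism ring $\Z$ and finite $2$-primary Tate-Shafarevich group.
\end{proposition}
\begin{proof}
The Weierstrass points and the singular points of the arrangement are rational, which gives (a).

Consider the line through $O$ and a singular point of multiplicity $\nu$. The local monodromy is the lift of a full twist of $\nu$ branch points. If $\nu$ is even, a circle around them lifts to two homologous non-separating curves, and the monodromy is the square of the transvection along a primitive vector. If $\nu$ is odd, the circle lifts to one separating curve, and the monodromy acts as $-1$ on the homology of one side and as $1$ on that of the other. In both cases the nonzero elementary divisors of the monodromy minus the identity are equal to $2$. This gives (b).

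For $\nu=2$ the fibre is nodal, and its vanishing point is the difference of the two Weierstrass points that collide. These differences generate $A[2]$, because the graph is connected. Two of them pair nontrivially exactly when the corresponding edges share one vertex. The resulting graph on the set of edges is connected and contains a triangle. This gives (c).

An endomorphism of $V$ that commutes with nontrivial powers of the transvections at the double points has their directions as eigenvectors. Adjacent directions have the same eigenvalue, so it is a scalar. Outside a thin set of $t$, the image of $G_k$ on the Tate module of $A_t$ contains the geometric monodromy group \cite[\S10.6]{Se1}, and then $\End_\kb(A_t)=\Z$. A thin set is not dense in $\prod_{v\nmid\infty}\PP^1(k_v)$ \cite[Theorem 3.5.3]{Se2}. So Theorem \ref{theorem: main} provides infinitely many $t$ with the required properties. The pencil is not isotrivial, so they give infinitely many isomorphism classes over $\kb$.
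\end{proof}

To compute $h(A)$ we use the following smooth model $X$ of the double plane. Blow up $O$ and the singular points. Above each point of odd multiplicity, blow up also the intersections of the exceptional curve with the lines. Then take the double cover. Let $\sigma$ be its involution, and denote by a superscript $-$ the subspace on which $\sigma=-1$.

Every component of a fibre of the blown-up plane over $\PP^1$ either lies in the branch curve or crosses it transversally somewhere. So all the components of the fibres of $X\to\PP^1$ are stable under $\sigma$. The Leray spectral sequence and the local invariant cycle theorem give
\begin{equation}\label{eq: leray}
H^1(\PP^1_\kb,j_*V)\simeq H^2(X_\kb,\Q_2(1))^-.
\end{equation}
It also follows that a divisor $C-\sigma C$ whose class on the generic fibre is torsion is numerically trivial. Therefore numerically independent divisors of this form, defined over $k$, give independent points of $A(k(t))$.

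A line that does not belong to the arrangement \emph{splits}, in the sense that its strict transform in $X_\kb$ has two components, exactly when it meets the arrangement only at points of even multiplicity. Suppose that it does so at $\nu$ points and misses $O$. Then the two components are disjoint, and their difference $\Delta$ satisfies
\begin{equation}\label{eq: intersection}
\Delta^2=2(1-\nu).
\end{equation}
If two such lines meet outside the arrangement, then $\Delta\cdot\Delta'=\pm2$.

We obtain arrangements with a prescribed number of split lines from the switching components of discrete tomography, described by polynomials as in \cite{HT}. For coprime integers $a,b$, the exponents of a polynomial in $\F_2[X^{\pm1},Y^{\pm1}]$ meet every line of direction $(a,b)$ in an even number of points if and only if the polynomial is divisible by the irreducible element $1+X^aY^b$.

\begin{lemma}\label{lemma: polynomials}
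Let $r\geq0$ and $g\geq\max(2,r^6)$, and put $\phi=\prod_{j=0}^{r-1}(1+XY^j)\in\F_2[X,Y]$. There are nonzero multiples $\phi_1=\phi,\phi_2,\dots,\phi_\kappa$ of $\phi$, with $\kappa\geq\max(3,r+1)$, that have $2g+2$ monomials altogether.
\end{lemma}
\begin{proof}
If $r\leq1$ we take them all equal to $\phi$. Let $r\geq2$. The number of monomials of $\phi$ is an even number $2n$, and
\[
2n\leq(r+1)\big(r(r-1)/2+1\big)\leq r^3.
\]
If $Z=\prod_jXY^j$, then $\phi$ and $Z\phi$ have only the monomial $Z$ in common. So $(1+Z)\phi$ has $4n-2$ monomials. Write $g+1=an+b(2n-1)$ with $0\leq b<n$. Then $an>r^6-2n^2\geq r^6/2\geq(r+1)n$. We take $a$ copies of $\phi$ and $b$ copies of $(1+Z)\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: ranks}]
Let $\phi_1,\dots,\phi_\kappa$ be as in Lemma \ref{lemma: polynomials}. Put $P_l(u,x)=\prod(x+\alpha u-\beta)$, the product being over the monomials $X^\alpha Y^\beta$ of $\phi_l$. In the plane with affine coordinates $(u,x)$ we consider the double cover
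\begin{equation}\label{eq: double plane}
w^2=\prod_{l=1}^\kappa P_l(u,\,x-c_l-d_lu),
\end{equation}
whose branch lines come in $\kappa$ blocks. Let $T\subset\Q$ be a finite set containing $0,\dots,r-1$ and the $u$-coordinates of the affine points at which two lines of one block meet.

Let the parameters $b=(c_l,d_l,O)$ range over a small dense open set $B\subseteq\Aff^{2\kappa+2}$. We may assume that lines of different blocks meet at affine double points with $u\notin T$, that $O$ is in general position, and that the surfaces $X_b$ form a smooth projective family $\cX\to B$. The graph of the arrangement contains a complete multipartite graph with at least three parts and six vertices. So the first hypothesis of Proposition \ref{prop: arrangement} holds.

By Hilbert's irreducibility theorem in the form of \cite[\S10.6]{Se1}, we can choose $b\in B(k)$ with two properties. The image of $G_k$ on $H^2(X_{b,\kb},\Q_2(1))$ contains the geometric monodromy group of the family, and the two points above $O$ are not defined over $k$. It remains to prove that $\rank A(k(t))\geq r\geq h(A)$ for this $b$.

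All the $\phi_l$ are divisible by $\phi$, and $\phi_1=\phi$ has no other factor $1+X^aY^{a'}$. Hence, among the line at infinity and the lines $u=u_0$ with $u_0\in T$, exactly the lines $u=0,\dots,r-1$ split. Their components are defined over $k$, because the right hand side of \eqref{eq: double plane} is monic in $x$. Let $\Delta_0,\dots,\Delta_{r-1}$ be the corresponding differences. Each of these lines meets the arrangement in at least $\kappa>r$ points, and they meet one another at a point at infinity that is not on the arrangement. By \eqref{eq: intersection} the matrix $(\Delta_i\cdot\Delta_j)$ is strictly diagonally dominant. This shows that $\rank A(k(t))\geq r$.

For the other inequality we work over $\kb$. Let $\Omega\subseteq\Aff^{2\kappa+2}\times\Aff^2$ be the open set on which $u\notin T$ and the right hand side of \eqref{eq: double plane} is nonzero. Let $\widetilde\Omega\to\Omega$ be the double cover and $\cL$ the associated local system of rank one. Replace each coordinate $c_l$ by $x_l=x-c_l-d_lu$. Then $\Omega$ becomes the product of an affine space and a topologically locally trivial fibration over the line with $T$ removed. The fibre is a product of $\kappa$ punctured lines, and on it $\cL$ is an external product of nontrivial local systems of rank one. By the K\"unneth formula the fibre has no cohomology in degrees less than $\kappa$. Since $\kappa\geq3$, we get
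\[
H^2(\widetilde\Omega,\Q_2)^-=H^2(\Omega,\cL)=0.
\]

Let $\eta\in H^2(X_{b,\kb},\Q_2(1))^-$ be fixed by $G_k$. It is fixed by the geometric monodromy group. By Deligne's theorem of the fixed part \cite[Th\'eor\`eme 4.1.1]{De}, it comes from a smooth compactification $\overline\cX$ of $\cX$. The birational map $\widetilde\Omega\dashrightarrow\overline\cX$ is defined outside a set of codimension at least two, whose removal does not change $H^2$. So the restriction of $\eta$ to $\widetilde\Omega_b$, with the points above $O$ deleted, comes from $H^2(\widetilde\Omega,\Q_2(1))$. It is then both invariant and anti-invariant under $\sigma$, hence zero.

Consequently $\eta$ is a linear combination of classes of curves in the complement of this open set. The only such curves not stable under $\sigma$ lie above the lines $u=0,\dots,r-1$ and above $O$. The group $G_k$ acts by a nontrivial character on the difference of the two curves above $O$. Therefore $\eta$ lies in the span of the $\Delta_j$, and \eqref{eq: leray} gives $h(A)\leq r$.
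\end{proof}

When roots of unity are available there are much smaller arrangements with many split lines.

\begin{proposition}\label{prop: cyclotomic}
Let $p$ be an odd prime, and let $k$ be a number field containing the $p$-th roots of unity. The conclusion of Theorem \ref{theorem: ranks} holds with $g=r=p-1$.
\end{proposition}
\begin{proof}
Consider $w^2=(u^p-1)(x^p-1)$, and a general point $O$ at which the right hand side is not a square in $k$. The graph is complete bipartite, with two parts of size $p$. The $p$ lines $x=\zeta u$ with $\zeta^p=1$ split over $k$. Each contains $p$ double points, and they all pass through the origin. With suitable signs, their differences $\Delta$ have self-intersection $2-2p$ and mutual intersection $2$. This matrix has rank $p-1$, so $\rank A(k(t))\geq p-1$.

Let $\Omega$ be the complement of the arrangement in the affine plane, and let $C$ be the curve $y^2=x^p-1$. The K\"unneth formula gives $H^2(\Omega_\kb,\cL)=H^1(C_\kb,\Q_2)^{\otimes2}$. The line at infinity does not split. So, as in the previous proof, the $G_k$-invariants of \eqref{eq: leray} inject into those of $H^1(C_\kb,\Q_2)^{\otimes2}(1)$. The Jacobian of $C$ has endomorphism ring $\Z[\zeta_p]$, and Faltings' theorem gives $h(A)\leq p-1$. We conclude by Proposition \ref{prop: arrangement}.
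\end{proof}

\end{document}
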